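\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bd}{\partial}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\set}[1]{\left\{#1\right\}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}

\title[A sphere with no attached holomorphic curves]{A smooth two-sphere in $\C^{2}$ with no attached holomorphic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
By a theorem of Bishop, every generic two-sphere in $\C^{2}$ contains the boundary of a holomorphic disc. We prove that the word ``generic'' cannot be removed. There is a $C^{\infty}$ embedded sphere, totally real away from two line segments, to which no compact bordered Riemann surface is attached, even if only continuity is required at the boundary. Every Jordan curve in this sphere is polynomially convex. There is also a sphere with exactly two complex points on which every attached curve has boundary of infinite length. We compute the polynomial hulls of all compact subsets of both spheres. The main step is an estimate for a family of complex curves whose boundaries all run into one thin spiral channel.
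\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper answers, in the negative, the question of whether every smoothly embedded two-sphere in $\C^{2}$ contains the boundary of a holomorphic disc. The counterexample excludes curves of every genus and with any number of boundary components.

Recall that the \emph{polynomial hull} $\widehat{X}$ of a compact set $X\subset\C^{n}$ consists of the points $x$ with $\abs{P(x)}\le\sup_{X}\abs{P}$ for all polynomials $P$, and that $X$ is \emph{polynomially convex} if $\widehat{X}=X$. A point of a real surface in $\C^{2}$ is \emph{complex} if the tangent plane there is a complex line, and \emph{totally real} otherwise. Smooth means $C^{\infty}$, and length means one-dimensional Hausdorff measure.

\begin{defn}
A \emph{curve attached to} $X\subset\C^{2}$ is a non-constant continuous map $u:\Sigma\to\C^{2}$, defined on a compact connected bordered Riemann surface, which is holomorphic in the interior and satisfies $u(\bd\Sigma)\subset X$.
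\end{defn}

Attached curves lie in $\widehat{X}$. A closed orientable surface in $\C^{2}$ is never polynomially convex \cite{browder,stout}, and one would like to account for this by an attached curve; see the introduction of \cite{DG}.

The case for this is strongest for spheres. A generic sphere has an elliptic complex point, and Bishop \cite{bishop} attached small discs near any such point. For generic spheres in suitable pseudoconvex boundaries the discs continue to a global filling \cite{BG,gromov,BK}. Forn{\ae}ss and Ma \cite{FM} found a sphere for which this continuation fails, but it still carries Bishop's local discs. At degenerate complex points, discs have been constructed under additional hypotheses by Wiegerinck \cite{wiegerinck} and Bharali \cite{bharali}. As for tori, Gromov \cite{gromov} attached a disc to every Lagrangian torus, and Alexander \cite{alexander} found a totally real torus with no attached disc, which does carry an annulus. In $\C^{3}$ every compact surface has an embedding whose hull is non-trivial and contains no disc at all \cite{IS}. We know of no earlier example of a smooth sphere in $\C^{2}$ without attached discs.

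\begin{theorem}\label{thm:main}
There is a smoothly embedded two-sphere $S\subset\C^{2}$, whose complex points form two straight line segments, with no attached curve. Every Jordan curve in $S$, and every compact subset of $S$ of finite length, is polynomially convex.
\end{theorem}

If one only wishes to exclude curves which are smooth up to the boundary, the segments can be replaced by points.

\begin{theorem}\label{thm:points}
There is a smoothly embedded two-sphere $S\subset\C^{2}$ with exactly two complex points such that $u(\bd\Sigma)$ has infinite length for every attached curve $u$. In particular, no attached curve is Lipschitz up to the boundary. Every compact subset of $S$ of finite length is polynomially convex.
\end{theorem}

In both examples the hulls can be described completely.

\begin{theorem}\label{thm:hull}
The spheres in Theorems \ref{thm:main} and \ref{thm:points} can be chosen to contain a one-parameter family of continua $\Gamma_{t}$ such that a compact set $X\subset S$ is polynomially convex if and only if it contains no $\Gamma_{t}$. The set $\widehat{S}\setminus S$ is the disjoint union of the sets $\widehat{\Gamma}_{t}\setminus\Gamma_{t}$, each of which is the graph of a holomorphic function over a simply connected plane domain.
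\end{theorem}

A simpler version of the construction applies to tori.

\begin{theorem}\label{thm:torus}
There is a smoothly embedded torus in $\C^{2}$, whose complex points form a single arc, with no attached curve. There is also a smoothly embedded torus with exactly one complex point such that $u(\bd\Sigma)$ has infinite length for every attached curve $u$.
\end{theorem}

Duval and Gayet \cite{DG} asked whether every \emph{totally real} torus in $\C^{2}$ has an attached curve, and proved that this holds for unknotted tori in $S^{3}$. We do not settle their question; Theorem \ref{thm:torus} shows that the answer is negative once an arc of complex points is allowed. Our surfaces are tangent to a complex curve to infinite order at their complex points, so the results also say nothing about real-analytic spheres.

\subsubsection*{Outline of paper}
In \S\ref{sec:spiral} we introduce spiral coordinates around a segment and around a point. After that, the two spheres are treated simultaneously. In \S\ref{sec:cylinder} we embed a cylinder in $\C\times\R$ so that none of its level curves is closed. The analytic work is in \S\ref{sec:estimates}, where the horizontal complex lines are bent so that the cylinder closes up smoothly. Theorems \ref{thm:main}--\ref{thm:hull} are proved in \S\ref{sec:curves}, and Theorem \ref{thm:torus} in \S\ref{sec:torus}. Appendix \ref{sec:kallin} contains the form of Kallin's lemma that we need.

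\subsection{Spheres in a real hyperplane}\label{sec:model}
The construction is best understood by starting from a case where discs always exist. Write $(w,z)$ for the coordinates on $\C^{2}$, and suppose that $S$ lies in the hyperplane $\C\times\R=\set{\im z=0}$. On an attached curve, $\im z$ is harmonic and vanishes on the boundary, so $z$ is a constant $t$. Attached curves therefore come from plane domains bounded by the level sets of the height function $z|_{S}$.

The Riemann map of a bounded domain extends continuously to the closed disc only if the boundary is locally connected. One can therefore spoil a \emph{single} level by letting it spiral onto a segment along which the height function is flat. By Sard's theorem, however, almost every level remains a union of smooth circles.

To spoil every level at once, we let all negative levels run into a thin channel which spirals onto one segment, and all positive levels into a channel which spirals onto another. The height function then has no limit at the segments. To repair this we replace the line $\set{z=t}$, for $t<0$, by the graph of
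\begin{equation}\label{eq:preview}
h_{t}(w)=-\exp\Big(-\sqrt{\log\big(e^{\log^{2}\abs{t}}+W(w)\big)}\Big),
\end{equation}
where $W$ is holomorphic and grows exponentially along the channel. When $W=0$ this formula gives $h_{t}=t$. The function $h_{t}$ tends to zero along the channel fast enough to make the surface smooth. It also agrees with $t$ to infinite order as $t\to0$, so the family joins smoothly to the corresponding family for $t>0$. Finally, $\re h_{t}$ is increasing in $t$, and this is enough to confine every attached curve to one graph.

\section{Spiral coordinates}\label{sec:spiral}
The letters $c,C,N$ denote positive constants which may change from line to line. In estimates for derivatives they may depend on the order of the derivative.

\subsection{The two models}
Let $\mathbb{H}$ be the open upper half-plane. Each model consists of a compact set $K\subset\R$, a holomorphic covering map $p$ defined on $\mathbb{H}$, a map $\xi(\tau,\theta)\in\mathbb{H}$ defined for $\tau>1$ and $\theta\in\R$, and a holomorphic function $V$ on $\mathbb{H}$.

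The \emph{segment model} depends on a small number $\delta>0$, and is given by
\[
K=[-\delta,\delta],\quad p(\xi)=\delta\cos\xi,\quad \xi=-\theta+\log(\tau+i),\quad V=e^{\xi}.
\]
Here $p$ covers $\C\setminus K$. The \emph{point model} is given by
\[
K=\set{0},\quad p(\xi)=10e^{i\xi},\quad \xi=\theta+\sqrt{\tau}+i\log\sqrt{\tau},\quad V=(\xi-i\log\xi)^{2}.
\]
Here $p$ covers $\set{0<\abs{w}<10}$. In both cases put $\varphi(\tau,\theta)=p(\xi(\tau,\theta))$.

\begin{lemma}\label{lem:models}
For sufficiently large $\tau_{0}$, the following hold on $\set{\tau\ge\tau_{0}}$.
\begin{enumerate}
\item The map $\varphi$ is a diffeomorphism from $[\tau_{0},\infty)\times\R/2\pi\Z$ onto $D\setminus K$, where $D$ is a smooth closed disc which shrinks to $K$ as $\tau_{0}\to\infty$. The loops $\varphi(\tau,\cdot)$ run counterclockwise.
\item All derivatives of $\varphi$ are bounded. Every derivative of $\varphi^{-1}$ is $O(\tau^{N})$.
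\item For $\abs{\theta}\le\pi$ we have $\abs{\im V}\le C$ and $c\tau\le\re V\le C\tau$, and every derivative of $V$ with respect to $(\tau,\theta)$ is $O(\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the segment model the loops $\varphi(\tau,\cdot)$ are confocal ellipses. We have
\[
\tau=\cot(\im\xi),\qquad \theta=-\re\xi-\log\sin(\im\xi),\qquad \frac{d\xi}{dw}=-\frac{1}{\delta\sin\xi},
\]
and $\abs{\sin\xi}\ge\im\xi\ge c/\tau$. This gives (i) and (ii). Part (iii) holds because $V=e^{-\theta}(\tau+i)$.

In the point model $\varphi=10\tau^{-1/2}e^{i(\theta+\sqrt{\tau})}$, so $\tau=100/\abs{w}^{2}$ and $\theta=\arg w-10/\abs{w}$. This gives (i) and (ii). With $\rho=\sqrt{\tau}$, expanding the logarithm yields
\[
\xi-i\log\xi=\rho+\theta+\frac{\log\rho-i\theta}{\rho}+O\Big(\frac{\log^{2}\rho}{\rho^{2}}\Big).
\]
Hence $\re V=\tau+O(\sqrt{\tau})$ and $\im V=-2\theta+o(1)$. The derivatives of positive order of $\xi-i\log\xi$ are bounded, which gives the rest of (iii).
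\end{proof}

Say that a smooth function $F(\tau,\theta)$ \emph{decays rapidly} if it and each of its derivatives is $O(\tau^{-n})$ for every $n$, uniformly in $\theta\in\R/2\pi\Z$.

\begin{lemma}\label{lem:extension}
If $F$ decays rapidly, then $F\circ\varphi^{-1}$, extended by zero over $K$, is smooth on $D$ and vanishes to infinite order on $K$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:models}(ii), the function and all its derivatives tend to zero at $K$. Let $f$ be any one of these, extended by zero. Integrating along a shortest segment to $K$ gives $f(w)=o(\operatorname{dist}(w,K))$. Thus $f$ is differentiable at the points of $K$, with derivative zero, and the lemma follows by induction.
\end{proof}

\subsection{Spiral loops}
A \emph{spiral} converging to a translate $a+K$ is a curve $\tau\mapsto a\pm\varphi(\tau,\theta(\tau))$, defined for large $\tau$, where $\theta(\tau)$ is a bounded smooth real function. A spiral accumulates at every point of $a+K$, since $\re\xi\to\infty$ along it.

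\begin{defn}
A \emph{spiral loop} is a compact set $\gamma\subset\C$ consisting of one or two disjoint translates of $K$, together with the same number of disjoint smooth lines properly embedded in their complement. We require that every end of these lines is a spiral converging to one of the translates, and that $\gamma$ becomes a Jordan curve when each translate is collapsed to a point.
\end{defn}

\begin{lemma}\label{lem:loops}
Let $\gamma$ be a spiral loop.
\begin{enumerate}
\item The complement of $\gamma$ has exactly one bounded component, and it is simply connected. Every proper closed subset of $\gamma$ is nowhere dense and has connected complement.
\item The length of $\gamma$ is infinite.
\item In the segment model, $\gamma$ is not locally connected.
\end{enumerate}
\end{lemma}
\begin{proof}
Collapsing one or two disjoint segments in the plane produces a plane. The first assertion of (i) is then the Jordan curve theorem. The lines are dense in $\gamma$, so a proper closed subset omits an open subarc of one of them. Removing this subarc from $\gamma$ leaves a set which collapses to an arc, and so has connected complement. As $\gamma$ is nowhere dense, the same holds for its closed subsets.

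In the segment model a spiral passes infinitely often from near one endpoint of the segment to near the other. In the point model a spiral has modulus $10/\sqrt{\tau}$ and argument $\sqrt{\tau}+O(1)$, so its $n$th turn has length at least $c/n$. This proves (ii).

For (iii), take a closed disc $B$ of radius $\delta/2$ about the midpoint of one of the segments. Every end of every line leaves $B$ at arbitrarily late times. Each point of a line therefore lies on a compact subarc with both endpoints outside $B$. The intersection of this subarc with $B$ is open and closed in $\gamma\cap B$. Thus the component of the midpoint in $\gamma\cap B$ misses the lines, and is not a neighbourhood of the midpoint in $\gamma$.
\end{proof}

\section{A cylinder without closed level curves}\label{sec:cylinder}
Let $Z=\R\times\R/2\pi\Z$, with coordinates $(s,\theta)$; we take $\theta\in[-\pi,\pi]$. Call a function on $Z$ \emph{odd} if it changes sign under $(s,\theta)\mapsto(-s,\theta+\pi)$. Fix $\kappa=1/50$ and set
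\[
w_{0}=\tanh s+e^{i\theta}\sech s,\qquad T_{0}=-\kappa\cos\theta\sech s.
\]
The odd map $(w_{0},T_{0})$ parametrizes a tilted ellipsoid in $\C\times\R$ with the two points $(\pm1,0)$ removed. Its projection to $\C$ has a fold along $\set{\cos\theta=\sinh s}$, and embeds each of the two sheets
\[
Z_{-}=\set{\cos\theta>\sinh s},\qquad Z_{+}=\set{\cos\theta<\sinh s}.
\]
The sheets are separated by a plane, since
\begin{equation}\label{eq:plane}
T_{0}+\tfrac{\kappa}{2}\re w_{0}=\tfrac{\kappa}{2}(\sinh s-\cos\theta)\sech s.
\end{equation}
We modify $T_{0}$ and then $w_{0}$.

\subsection{The height function}
Let $a(x)=e^{-1/x}$ for $x>0$ and $a(x)=0$ for $x\le0$. Let $B(\theta)=a(\cos2\theta)$ for $\abs{\theta}\le\pi/4$, and $B(\theta)=0$ on the rest of the circle. Define the odd function
\begin{equation}\label{eq:T}
T(s,\theta)=T_{0}(s,\theta)-a(\tfrac12-s)B(\theta)+a(\tfrac12+s)B(\theta+\pi).
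\end{equation}
As $\sinh(1/2)<\cos(\pi/4)$, the two corrections are supported in $Z_{-}$ and $Z_{+}$ respectively. The sign of $T$ is the sign of $-\cos\theta$.

\begin{lemma}\label{lem:levels}
The function $T$ has no critical points, and its image is $(-1/e,1/e)$. For $t<0$ in this interval, $\set{T=t}$ is a single line, both of whose ends are graphs $\theta=\theta(s)$ going to $s=-\infty$. For $t>0$ the same holds with $s=+\infty$. The zero level consists of the two lines $\theta=\pm\pi/2$.
\end{lemma}
\begin{proof}
The function $T$ is even in $\theta$, and $\bd_{\theta}T>0$ for $0<\theta<\pi$. Moreover $T(s,0)=-m(s)$ and $T(s,\pi)=m(-s)$, where
\[
m(s)=\kappa\sech s+e^{-1}a(\tfrac12-s).
\]
It therefore suffices to show that $m$ decreases from $1/e$ to $0$ with $m'<0$. The limits are clear, as is the sign of $m'$ for $s>0$. For $s\le0$ put $x=\frac12-s\ge\frac12$. Using $x^{2}e^{-x}\le4e^{-2}$, we obtain
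\[
m'(s)\le2\kappa e^{1/2-x}-\frac{e^{-1-1/x}}{x^{2}}\le\frac{8\kappa e^{-3/2}-e^{-3}}{x^{2}}<0.\qedhere
\]
\end{proof}

\subsection{The projection}
The map $w_{0}$ sends $\set{s\le-3}\subset Z_{-}$ diffeomorphically onto $\Delta\setminus\set{-1}$, where $\Delta$ is the closed disc with centre $-\tanh3$ and radius $\sech3<1/10$. Let $x_{0}$ be the leftmost point of $\Delta$, and put $K_{\pm}=\pm1+K$.

Choose $\delta$ small and $\tau_{0}>3$ large, so that $-1+D$ lies in the interior of $\Delta$. Choose a diffeomorphism
\[
w:\set{s\le-3}\to\Delta\setminus K_{-}
\]
which equals $w_{0}$ near $s=-3$ and satisfies
\begin{equation}\label{eq:end}
w(s,\theta)=-1+\varphi(-s,\theta)\qquad\text{for }s\le-\tau_{0}.
\end{equation}
This is possible because the region between the two prescribed collars is an annulus, and both collars are parametrized counterclockwise. Extend $w$ to an odd function on $Z$ by setting $w=w_{0}$ for $\abs{s}\le3$.

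\begin{prop}\label{prop:cylinder}
The map $(w,T):Z\to\C\times\R$ has the following properties.
\begin{enumerate}
\item It is an injective immersion.
\item We have $T>0$ at every point with $s>-3$ and $w\in\Delta$, and at every point with $w\in(-\infty,x_{0}]$.
\item For $\abs{t}<1/e$, the closure $\gamma_{t}$ of $w(\set{T=t})$ is a spiral loop. It is obtained by adding $K_{-}$ if $t<0$, adding $K_{+}$ if $t>0$, and adding both if $t=0$.
\end{enumerate}
\end{prop}
\begin{proof}
The map is unchanged near the fold, and $w$ still embeds each of $Z_{\pm}$. On $Z_{-}$ we have $T+\frac{\kappa}{2}\re w<0$. For $s\ge-3$ this follows from \eqref{eq:plane} and $T\le T_{0}$. For $s\le-3$ it follows from $T<\kappa/10$ and $\re w<-1/2$. The opposite inequality holds on $Z_{+}$ by symmetry, and (i) follows.

A point with $s>-3$ and $w\in\Delta$ lies in $Z_{+}$, so $T>-\frac{\kappa}{2}\re w>0$ there. At a point with $w\in(-\infty,x_{0}]$ we have $w=w_{0}$, and hence $\theta=0$ or $\theta=\pi$. The first case would give $w>-1$. Thus $\theta=\pi$ and $T>0$. This proves (ii).

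By (ii), $w(\set{T\le0})$ misses $K_{-}$, and by symmetry $w(\set{T\ge0})$ misses $K_{+}$. Now (iii) follows from (i), \eqref{eq:end} and Lemma \ref{lem:levels}.
\end{proof}

\section{Estimates in the spiral channel}\label{sec:estimates}
This section defines the functions \eqref{eq:preview} and proves that they turn the cylinder into a smooth sphere. We use Mergelyan's theorem in its usual form: if $A\subset\C$ is compact with connected complement, then every function continuous on $A$ and holomorphic in its interior is a uniform limit of polynomials on $A$. Recall also that the hull of a compact plane set is the complement of its unbounded complementary component.

\subsection{The leaves}
Let $A_{-}$ be the hull of the compact set $w(\set{T\le0})\cup K_{-}\cup K_{+}\subset\C$, and let $A_{+}=-A_{-}$. By Proposition \ref{prop:cylinder}(ii), the connected unbounded set
\[
w(\set{s\le-3,\ \abs{\theta}>\pi/2})\cup(-\infty,x_{0}]
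\]
is disjoint from $A_{-}$. It follows that no point of $K_{-}$ is interior to $A_{-}$. It also follows that, inside $-1+D$, the set $A_{-}\setminus K_{-}$ coincides with the \emph{channel}
\[
-1+\varphi(\set{\tau\ge\tau_{0},\ \abs{\theta}\le\pi/2}).
\]

Slit the annulus $\set{\abs{w+1}<10}\setminus K_{-}$ along the curve $w(\set{s\le-3,\theta=\pi})\cup(-\infty,x_{0}]$. The result is a simply connected domain $\Omega$ containing $A_{-}\setminus K_{-}$. On $\Omega$ choose the branch of $\xi=p^{-1}(w+1)$ which agrees with $\xi(\tau,\theta)$ for $\tau\ge\tau_{0}$ and $\abs{\theta}<\pi$. In this way $V$ becomes a holomorphic function on $\Omega$.

Introduce the truncated sector
\[
Q=\set{\zeta\in\C:\re\zeta>e^{4},\ \abs{\im\zeta}<\re\zeta}.
\]
Choose $\epsilon>0$ so that $\epsilon\abs{\im V}\le\pi/8$ on the channel, and set
\[
W=C_{0}+e^{\epsilon V}.
\]
The set $A_{-}\setminus K_{-}$ is the union of the channel and a compact subset of $\Omega$. We may therefore choose the constant $C_{0}>e^{4}$ so large that the open set $\Omega_{-}=W^{-1}(Q)$ contains $A_{-}\setminus K_{-}$. Put $\Omega_{+}=-\Omega_{-}$, and note that $K_{+}\subset\Omega_{-}$ and $K_{-}\subset\Omega_{+}$. On the channel, Lemma \ref{lem:models}(iii) gives
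\begin{equation}\label{eq:W}
e^{c\tau}\le\abs{W}\le e^{C\tau},\qquad \abs{\bd^{\alpha}W}\le C\tau^{N}\abs{W}.
\end{equation}
Here and below $\bd^{\alpha}$ denotes a derivative with respect to $(\tau,\theta)$.

Using principal branches, let
\[
g(\zeta)=\exp(-\sqrt{\log\zeta}),\qquad b(t)=\exp(\log^{2}\abs{t}).
\]
For $-1<t<0$ we have $g(b(t))=-t$ and $b'(t)>0$. By induction on $k$,
\begin{equation}\label{eq:gb}
\abs{g^{(k)}(\zeta)}\le C\abs{\zeta}^{-k}e^{-\sqrt{\log\abs{\zeta}}},\qquad \abs{b^{(k)}(t)}\le C\,b(t)\abs{t}^{-2k}
\end{equation}
for $\zeta\in Q$ and $-1/e\le t<0$.

\begin{defn}
Set $h_{0}=0$. For $-1<t<0$ define $h_{t}$ on $\Omega_{-}\cup K_{-}$ by
\[
h_{t}=-g(b(t)+W)\ \text{ on }\Omega_{-},\qquad h_{t}=0\ \text{ on }K_{-}.
\]
For $0<t<1$ define $h_{t}$ on $\Omega_{+}\cup K_{+}$ by $h_{t}(w)=-h_{-t}(-w)$.
\end{defn}

\begin{lemma}\label{lem:leaves}
The following statements hold, as do their mirror images for $t\ge0$.
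\begin{enumerate}
\item For $t\le0$, the function $h_{t}$ is a uniform limit of polynomials on $A_{-}$.
\item The function $E_{-}$, equal to $h_{t}(w)-t$ for $t<0$ and to $0$ for $t\ge0$, is smooth on $\Omega_{-}\times(-1,1)$.
\item For $w\in\Omega_{-}$ and $-1<t\le0$ we have $\re\bd_{t}h_{t}(w)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:W} and \eqref{eq:gb}, $h_{t}$ tends to zero along the channel. So it is continuous on $A_{-}$ and holomorphic in the interior, and (i) is Mergelyan's theorem.

For small $t<0$ the segment from $b(t)$ to $b(t)+W$ lies in $Q$, and
\begin{equation}\label{eq:E}
E_{-}=-W\int_{0}^{1}g'(b(t)+\lambda W)\,d\lambda.
\end{equation}
By \eqref{eq:gb}, every derivative of this expression is $O(b(t)^{-1}\abs{t}^{-N})$, locally uniformly in $w$. This tends to zero with $t$, proving (ii).

At $t=0$ the derivative in (iii) is $1$. For $t<0$, with $\zeta=b(t)+W\in Q$,
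\[
\bd_{t}h_{t}=b'(t)\,\frac{g(\zeta)}{2\zeta\sqrt{\log\zeta}}.
\]
Since $\re\log\zeta>4$ and $\abs{\im\log\zeta}<\pi/4$, the arguments of $\zeta$, $g(\zeta)$ and $\sqrt{\log\zeta}$ are at most $\pi/4$, $\pi/16$ and $\pi/32$ in absolute value. The sum of these is less than $\pi/2$.
\end{proof}

Write $E_{+}(w,t)=-E_{-}(-w,-t)$, so that $h_{t}=t+E_{-}+E_{+}$ over $\Omega_{-}\cap\Omega_{+}$.

\subsection{Decay at the ends}
Define an odd function on $Z$ by
\[
F(s,\theta)=h_{T(s,\theta)}(w(s,\theta)).
\]
We have $w\in\Omega_{-}$ where $T\le0$ and $w\in\Omega_{+}$ where $T\ge0$. Hence $F$ is well defined, and it is smooth by Lemma \ref{lem:leaves}(ii).

\begin{lemma}\label{lem:decay}
The function $(\tau,\theta)\mapsto F(-\tau,\theta)$ decays rapidly.
\end{lemma}
\begin{proof}
Take $\tau=-s$ large. By \eqref{eq:T},
\begin{equation}\label{eq:Tend}
-T=\kappa\cos\theta\sech\tau+a(\tfrac12+\tau)B(\theta).
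\end{equation}
Where $T<0$, put $L=-\log\abs{T}>1$ and write $b=b(T)=e^{L^{2}}$. We treat two overlapping ranges of $\theta$.

\smallskip
\emph{Case 1: $\abs{\theta}>\pi/4$.} Here $B=0$, so $T$ and all its derivatives are $O(e^{-\tau})$. We have
\[
F=T+E_{+}(w,T)+E,
\]
where $E=E_{-}(w,T)$ for $\abs{\theta}<\pi/2$ and $E=0$ otherwise. The function $E_{+}$ is smooth near $K_{-}\times\set{0}$ and vanishes for $t=0$, and the derivatives of $w$ are bounded. Therefore all derivatives of the first two terms are $O(e^{-\tau})$.

It remains to bound the derivatives of $E$ for $\pi/4<\abs{\theta}<\pi/2$. There $\abs{T}\le e^{-\tau}$, that is, $L\ge\tau$. By \eqref{eq:W} and \eqref{eq:gb},
\[
\abs{\bd^{\alpha}W}\le Ce^{NL},\qquad \abs{\bd^{\alpha}(b+\lambda W)}\le Cbe^{NL}\quad(0\le\lambda\le1).
\]
Differentiate \eqref{eq:E}. Each resulting term is the product of one derivative of $W$, a factor $g^{(k+1)}(b+\lambda W)=O(b^{-k-1})$, and $k$ derivatives of $b+\lambda W$. Consequently
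\[
\abs{\bd^{\alpha}E}\le Ce^{-L^{2}+NL}\le Ce^{-L}\le Ce^{-\tau}.
\]

\smallskip
\emph{Case 2: $\abs{\theta}<\pi/3$.} We first show that
\begin{equation}\label{eq:logT}
\abs{\bd^{\alpha}T}\le C\abs{T}L^{N}.
\end{equation}
Both terms in \eqref{eq:Tend} are non-negative. Each derivative of the first is bounded by a multiple of that term, because $\cos\theta>1/2$. In the second, the factor $a(\frac12+\tau)$ is bounded away from zero and has bounded derivatives, while $\abs{B^{(k)}}\le CB\abs{\log B}^{2k}$ where $B>0$. At such a point write $B=\mu\abs{T}$, with $0<\mu\le C$. Then
\[
B\abs{\log B}^{2k}\le\abs{T}\,\mu\,(L+\abs{\log\mu})^{2k}\le C\abs{T}L^{2k}.
\]
Where $B=0$, all its derivatives vanish. This proves \eqref{eq:logT}.

It follows that $\abs{\bd^{\alpha}L}\le CL^{N}$, and hence $\abs{\bd^{\alpha}b}\le CbL^{N}$. Put $\zeta=b+W$ and $\Lambda=\log\abs{\zeta}$. Since $\re W>0$, we have $\abs{\zeta}\ge b$ and $\abs{\zeta}\ge\abs{W}$. In particular $\Lambda\ge L^{2}$ and $\Lambda\ge c\tau$. Together with \eqref{eq:W}, this gives
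\[
\abs{\bd^{\alpha}\zeta}\le C\abs{\zeta}\Lambda^{N}.
\]
Since $F=-g(\zeta)$, the chain rule and \eqref{eq:gb} yield
\[
\abs{\bd^{\alpha}F}\le C\Lambda^{N}e^{-\sqrt{\Lambda}}\le Ce^{-c\sqrt{\tau}}.\qedhere
\]
\end{proof}

\subsection{The sphere}
Define
\[
S=(w,F)(Z)\cup\big((K_{-}\cup K_{+})\times\set{0}\big)\subset\C^{2}.
\]

\begin{prop}\label{prop:sphere}
The set $S$ is a smoothly embedded two-sphere. Its set of complex points is $(K_{-}\cup K_{+})\times\set{0}$.
\end{prop}
\begin{proof}
Glue the interiors of $\Delta$ and $-\Delta$ to the two ends of $Z$ by the map $w$. The result $Z\cup K_{-}\cup K_{+}$ is a cylinder capped by two discs, so it is a sphere. By Lemmas \ref{lem:extension} and \ref{lem:decay} and by symmetry, $(w,F)$ extends to a smooth map on this sphere. Near $K_{\pm}$ the extension parametrizes the graph of a function vanishing to infinite order on $K_{\pm}$. It is an immersion there, with tangent plane $\C\times\set{0}$ at the points of $K_{\pm}$.

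By Lemma \ref{lem:leaves}, the map $(w,t)\mapsto(w,h_{t}(w))$ is an injective immersion near $(w,T)(Z)$, and $\re F$ has the same sign as $T$. Hence $(w,F)$ is an injective immersion on $Z$. A point of $Z$ with $w\in K_{\pm}$ has $T\ne0$, by Proposition \ref{prop:cylinder}(ii), and so $F\ne0$ there. The extended map is thus an injective immersion of a compact surface.

Finally, $(w,F)(Z)$ lies in the real hypersurface parametrized by $(w,h_{t}(w))$. The only complex line tangent to this hypersurface at a point is $\set{dt=0}$. A complex point of $(w,F)(Z)$ would therefore be a critical point of $T$, and there are none.
\end{proof}

\section{Attached curves and hulls}\label{sec:curves}
Set $\gamma_{\pm1/e}=K_{\pm}$, and for $\abs{t}\le1/e$ define
\[
\Gamma_{t}=\set{(w,h_{t}(w)):w\in\gamma_{t}}\subset S,\qquad q_{t}(w,z)=z-h_{t}(w).
\]
Let $S_{\pm}=S\cap\set{\pm\re z\ge0}$, so that $S_{\pm}\subset A_{\pm}\times\C$. The strict monotonicity in Lemma \ref{lem:leaves}(iii) has three consequences:
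\begin{enumerate}[label=(\alph*)]
\item On $S$, the function $\re q_{0}=\re z$ vanishes exactly on $\Gamma_{0}$, where $q_{0}=0$.
\item On $S_{-}$, for $-1/e\le t\le0$, the function $\re q_{t}$ vanishes exactly on $\Gamma_{t}$, where $q_{t}=0$.
\item On $S_{-}$ we have $\re q_{0}\le0\le\re q_{-1/e}$.
\end{enumerate}
Since $S=-S$, the corresponding statements hold for $S_{+}$.

\subsection{Attached curves}
The next result replaces the maximum principle argument of \S\ref{sec:model}.

\begin{prop}\label{prop:curves}
If $u:\Sigma\to\C^{2}$ is attached to $S$, then $u(\bd\Sigma)=\Gamma_{t}$ for some $t$ with $\abs{t}<1/e$.
\end{prop}
\begin{proof}
We begin with an observation. Suppose that $q$ is continuous on $\Sigma$ and holomorphic in the interior, and that $q(\bd\Sigma)\cap i\R\subset\set{0}$. The two open imaginary half-axes lie in the unbounded component of $\C\setminus q(\bd\Sigma)$, so $q$ omits them. By the open mapping theorem, either $q\equiv0$ or $\re q$ has no zero in the interior.

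Apply this to $z\circ u$, using (a). If $z\circ u\equiv0$, set $t=0$. Otherwise we may assume by symmetry that $\re z\circ u<0$ in the interior. Then $u(\bd\Sigma)\subset S_{-}$, and so $u(\Sigma)\subset A_{-}\times\C$. By Lemma \ref{lem:leaves}(i), the functions $q_{t}\circ u$ with $-1/e\le t\le0$ are continuous on $\Sigma$ and holomorphic in the interior. Fix an interior point $x$. By (c) and the maximum principle,
\[
\re q_{0}(u(x))\le0\le\re q_{-1/e}(u(x)).
\]
Hence $\re q_{t}(u(x))=0$ for some $t$. By (b) and the observation, $q_{t}\circ u\equiv0$.

In either case $u(\bd\Sigma)\subset\Gamma_{t}$ and $z\circ u=h_{t}(w\circ u)$. Therefore $w\circ u$ is not constant, and the hull of the set $w(u(\bd\Sigma))\subset\gamma_{t}$ has non-empty interior. This excludes $t=\pm1/e$. By Lemma \ref{lem:loops}(i), it also forces $w(u(\bd\Sigma))=\gamma_{t}$.
\end{proof}

\subsection{Hulls}
\begin{prop}\label{prop:hull}
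Let $X\subset S$ be compact, and let $X_{t}\subset\gamma_{t}$ be the projection of $X\cap\Gamma_{t}$. Then
\[
\widehat{X}=\bigcup_{\abs{t}\le1/e}\set{(w,h_{t}(w)):w\in\widehat{X}_{t}}.
\]
\end{prop}
\begin{proof}
For $t\le0$ we have $\widehat{X}_{t}\subset A_{-}$, and for any polynomial $P$ the function $P(w,h_{t}(w))$ is a uniform limit of polynomials on $A_{-}$. This and its mirror image show that the right side lies in $\widehat{X}$.

Conversely, let $x\in\widehat{X}$. By (a) and Lemma \ref{lem:kallin}, applied with $q=\pm z$, the point $x$ lies in the hull of $X\cap S_{-}$ or in the hull of $X\cap S_{+}$. We may thus assume $X\subset S_{-}$. Then $\widehat{X}\subset A_{-}\times\C$, and each $q_{t}$ with $-1/e\le t\le0$ is a uniform limit of polynomials on $\widehat{X}$. The inequalities (c) extend to $\widehat{X}$, so $\re q_{t}(x)=0$ for some $t$. By (b) and Lemma \ref{lem:kallin}, $q_{t}(x)=0$ and $x$ lies in the hull of $X\cap\Gamma_{t}$. The first coordinate of $x$ therefore lies in $\widehat{X}_{t}$.
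\end{proof}

\subsection{Conclusion of the proofs}
\begin{proof}[Proof of Theorem \ref{thm:hull}]
Use the continua $\Gamma_{t}$ with $\abs{t}<1/e$. The sets $X_{\pm1/e}$ lie in $\R$ and are polynomially convex. By Lemma \ref{lem:loops}(i), every other $X_{t}$ is polynomially convex unless it equals $\gamma_{t}$. In that case its hull is obtained by adding a simply connected domain $R_{t}$. The graphs of the functions $h_{t}$ over the domains $R_{t}$ are pairwise disjoint by Lemma \ref{lem:leaves}(iii), and they miss $S$ by (a) and (b). The theorem now follows from Proposition \ref{prop:hull}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:points}]
Proposition \ref{prop:sphere} identifies the complex points. In either model every $\Gamma_{t}$ with $\abs{t}<1/e$ has infinite length, by Lemma \ref{lem:loops}(ii). So compact subsets of finite length are polynomially convex, and by Proposition \ref{prop:curves} the boundary of any attached curve has infinite length. Taking the point model proves Theorem \ref{thm:points}.

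Now take the segment model. By Lemma \ref{lem:loops}(iii), none of these $\Gamma_{t}$ is locally connected. A continuous image of a finite union of circles is locally connected, so Proposition \ref{prop:curves} shows that there is no attached curve. Every subcontinuum of a Jordan curve is locally connected, so a Jordan curve contains no $\Gamma_{t}$ and is polynomially convex. This proves Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
In the point model each $\gamma_{t}$ is a Jordan curve, so the Riemann map of $R_{t}$ does give a continuous attached disc. These discs shrink to a complex point as $t\to\pm1/e$, as Bishop's discs do. Unlike Bishop's discs, they all contain a complex point in their boundary.
\end{remark}

\section{The torus}\label{sec:torus}
We start from Alexander's torus \cite{alexander}, in the form described in \cite{DG}. All of its attached curves lie in a single fibre of the function $zw$. Thus only one level has to be spoiled, and the estimates of \S\ref{sec:estimates} are not needed.

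\begin{proof}[Proof of Theorem \ref{thm:torus}]
Let $\sigma:\R/2\pi\Z\to\C\setminus\set{0}$ be an immersed figure eight, with one transverse double point $\sigma(0)=\sigma(\pi)=1$ and with winding numbers $+1$ and $-1$ about its two lobes. Arrange that $\sigma(\lambda)=1+\lambda$ near $\lambda=0$. Let $\rho$ be a positive smooth function on $\R/2\pi\Z$ with $\rho(\lambda)=1+\lambda$ near $0$ and $\rho(\pi)=2$. Then
\[
M_{0}=\set{(w,z):zw=\sigma(\lambda)\text{ and }\abs{w}=\rho(\lambda)\text{ for some }\lambda}
\]
is an embedded torus. It is totally real, as one sees in the holomorphic coordinates $(w,zw)$.

The part of $M_{0}$ with $\lambda$ near $0$ is the graph $zw=1+\lambda(w)$, where $\lambda(w)=\abs{w}-1$. On a small disc $\Delta'$ about $w=1$, choose smooth positively oriented coordinates, centred at $1$, whose polar form $(r,\theta)$ satisfies $\lambda=-r\cos\theta$. As in \S\ref{sec:cylinder}, for small $\delta$ there is a diffeomorphism
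\[
\Theta:\Delta'\setminus\set{1}\to\Delta'\setminus(1+K)
\]
which is the identity near $\bd\Delta'$ and sends $(r,\theta)=(e^{-\tau},\theta)$ to $1+\varphi(\tau,\theta)$ for large $\tau$. By Lemma \ref{lem:extension}, $\lambda\circ\Theta^{-1}$ extends by zero to a smooth real function whose critical set is $1+K$. Replace $\lambda$ by this function over $\Delta'$. The result is an embedded torus $M$ whose complex points are the points of $\set{zw=1}$ over $1+K$. It still carries a continuous function $\lambda:M\to\R/2\pi\Z$ with $zw=\sigma(\lambda)$.

For $c$ on the figure eight, let $Y_{c}$ be the projection of $M\cap\set{zw=c}$ to the $w$-plane. If $c\ne1$, then $Y_{c}$ is a Jordan curve surrounding $0$. The set $Y_{1}$ is the disjoint union of the circle $\abs{w}=2$ and a spiral loop $\gamma$.

Let $u:\Sigma\to\C^{2}$ be attached to $M$, and let $k$ be the total degree of $\lambda\circ u$ on $\bd\Sigma$. The holomorphic function $(zw)\circ u$ has degree $k$ over one lobe and $-k$ over the other. Both degrees are non-negative, so $k=0$. The function therefore takes all its values on the figure eight, and is a constant $c\ne0$. In particular $w\circ u$ is non-constant and omits $0$. By the argument principle, the complement of $w(u(\bd\Sigma))\subset Y_{c}$ has a bounded component not containing $0$.

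This is impossible for $c\ne1$. For $c=1$ it is impossible unless $w(u(\bd\Sigma))$ contains all of $\gamma$, by the argument of Lemma \ref{lem:loops}(i). Each boundary circle of $\Sigma$ maps into $\gamma$ or into $\abs{w}=2$, so $\gamma$ is the continuous image of a finite union of circles. In the segment model this contradicts Lemma \ref{lem:loops}(iii). In the point model it shows, by Lemma \ref{lem:loops}(ii), that $u(\bd\Sigma)$ has infinite length.
\end{proof}

\appendix
\section{Kallin's lemma}\label{sec:kallin}
The following is a version of Kallin's separation lemma \cite{kallin}; see also \cite{stout}. We include the standard proof because our function $q$ is only a limit of polynomials.

\begin{lemma}\label{lem:kallin}
Let $X\subset\C^{n}$ be compact, and let $q$ be a uniform limit of polynomials on $\widehat{X}$ with $q(X)\cap i\R\subset\set{0}$. Let $x\in\widehat{X}$.
\begin{enumerate}
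\item If $\re q(x)=0$, then $q(x)=0$ and $x$ lies in the hull of $X\cap\set{q=0}$.
\item If $\re q(x)<0$, then $x$ lies in the hull of $X\cap\set{\re q\le0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ be the hull of $q(X)\cup\set{0}$. Then $q(\widehat{X})\subset Y$ and $Y\cap i\R=\set{0}$. If $k$ is continuous on $Y$ and holomorphic in its interior, then $k\circ q$ is a uniform limit of polynomials on $\widehat{X}$, by Mergelyan's theorem. Let $P$ be any polynomial.

In case (i) we have $q(x)=0$. Take $k(\zeta)=\exp(-(i\zeta)^{1/4})$, with the principal branch. Then $k(0)=1$ and $\abs{k}<1$ on the rest of $Y$. The claim follows by letting $j\to\infty$ in
\[
\abs{P(x)}\le\sup_{X}\abs{P}\abs{k\circ q}^{j}.
\]
In case (ii), take $k(\zeta)=\zeta$ for $\re\zeta\le0$ and $k(\zeta)=0$ for $\re\zeta\ge0$. Then
\[
\abs{P(x)}^{j}\abs{q(x)}\le\sup_{X}\abs{q}\cdot\sup_{X\cap\set{\re q\le0}}\abs{P}^{j}.
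\]
Take $j$th roots and let $j\to\infty$.
\end{proof}

\end{document}
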